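\documentclass[a4paper,12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[american]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\IC}{\mathbb C}
\newcommand{\IN}{\mathbb N}
\newcommand{\IR}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
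\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[KMS-symmetric Dirichlet forms and derivations]{A Characterization of Unbounded KMS-Symmetric Dirichlet Forms by Derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vernooij and Wirth recently characterized the bounded quantum Dirichlet forms for a faithful normal state in terms of derivations, and proved one implication for unbounded forms. We prove the equivalence for all completely Dirichlet forms, bounded or not and conservative or not, with respect to an arbitrary normal semifinite faithful weight. These forms are exactly the squares of closable derivations that intertwine the modular group with a group $(\cV_s)$ such that $\cV_{-i/2}$ is accretive and the exponential growth rate is less than $3\pi$. The constant $3\pi$ is optimal. We also determine which unbounded forms have an integral representation as in the bounded case, prove that the derivation is unique for these forms, and show that it is not unique in general.
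\end{abstract}

\maketitle

\section{Introduction}

A symmetric semigroup of completely positive contractions on a von Neumann algebra is encoded by a closed quadratic form on the standard Hilbert space, called a completely Dirichlet form. If the reference weight is a trace, Cipriani and Sauvageot \cite{CS03} showed that these forms are the squares of closable derivations with values in Hilbert bimodules. Both directions of this theorem are useful. One equips a given semigroup with a differential calculus. The other produces a semigroup from a derivation that only has to be known on a small algebra, for instance the polynomials in a set of generators.

For a non-tracial weight there are two main notions of symmetry. GNS symmetry forces the semigroup to commute with the modular group. Here Wirth constructed the derivation and proved its uniqueness in \cite{Wir22}, and he proved the converse for derivations with values in \emph{normal} bimodules in \cite{Wir24}. The proof of the converse uses Haagerup reduction and therefore depends on commutation with the modular group. It is asked in \cite{Wir24} whether the result extends to the weaker notion of KMS symmetry, which is the setting of the general theory of Dirichlet forms due to Goldstein--Lindsay \cite{GL95,GL99} and Cipriani \cite{Cip97}.

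For KMS symmetry with respect to a state $\phi$, Park \cite{Par00} and Bahn--Ko \cite{BK02} constructed Dirichlet forms by averaging squares of commutators over the modular group, and Ko \cite{Ko07} found an integral representation of bounded generators. Vernooij and Wirth showed in \cite{VW23} that every conservative completely Dirichlet form is the square of a derivation. Not every derivation gives rise to a Dirichlet form, however, and in \cite{VW26} they identified the missing structure: The derivation intertwines $(\Delta^{is})$ with a strongly continuous, usually non-unitary group $(\cV_s)$ for which $\cV_{-i/2}$ is accretive. This condition characterizes the \emph{bounded} conservative forms \cite[Theorem 3.9]{VW26}. For unbounded forms they proved that it is necessary \cite[Theorem 6.6]{VW26}.

In this article we prove the characterization in general (Theorem~\ref{thm:main}). If $\phi$ is any normal semifinite faithful weight, then a quadratic form $\cE$ is completely Dirichlet if and only if
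\begin{equation*}
\dom(\cE)=\dom(\bar\delta),\qquad \cE(a)=\norm{\bar\delta(a)}^2
\end{equation*}
for a closable real derivation $\delta$ on a dense Tomita algebra that intertwines $(\Delta^{is})$ with a covariant group $(\cV_s)$ such that $\cV_{-i/2}$ is accretive and
\begin{equation}\label{eq:growth}
\norm{\cV_s}=O(e^{\omega\abs s})\quad\text{for some }\omega<3\pi.
\end{equation}
The form may be unbounded and non-conservative, and the bimodule need not be normal. The last point improves on \cite{Wir24} already in the GNS-symmetric case.

Condition \eqref{eq:growth} is not needed for bounded forms, but in general it cannot be dropped or weakened to $\omega=3\pi$. We construct a closable derivation that has all the other properties and satisfies $\norm{\cV_s}=e^{3\pi s}$, but whose square is not completely Dirichlet (Proposition~\ref{prop:sharp}). So the literal converse of \cite[Theorem 6.6]{VW26} is false.

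The difficulty in the converse is that the Dirichlet property refers to the order of $L^2(M)$, and there is no functional calculus in the Tomita algebra that produces, say, the positive part of a vector. Our substitute is the path which in the notation of Haagerup's $L^p$ spaces reads
\begin{equation*}
\lambda\mapsto\big((1-\lambda)\phi+\lambda\xi^2\big)^{1/2},\qquad 0\leq\lambda<1.
\end{equation*}
If this vector lies in the domain of $\bar\delta$, the product rule predicts a linear equation for its derivative. Accretivity makes this equation uniquely solvable, and the solution is real analytic in $\lambda$. The Taylor coefficients at $\lambda=0$ lie in the graph of $\bar\delta$, and an analytic curve cannot leave a closed subspace. An inequality going back to Reid \cite{Rei51} then gives the sharp energy estimate.

Finally, we examine two further properties of bounded forms, namely the integral representation \cite[Theorem 3.3]{VW26} and the uniqueness of the derivation, which was left open for unbounded forms in \cite{VW23}. We show that the limits $\cE_\pm(a)=\lim_{s\to\pm\infty}e^{-2\pi\abs s}\cE(\Delta^{is}a)$ exist on a natural core, and that there
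\begin{equation*}
\cE(a)=\int_\IR\norm{d(\Delta^{it}a)}^2\frac{2\,dt}{\cosh2\pi t}+\cE_+(a)+\cE_-(a)
\end{equation*}
for a derivation $d$. If $\cE_\pm=0$, then $\delta$ is unique. On the other hand, half-sided translations in the sense of Borchers \cite{Bor92} give forms with $\cE=\cE_+$, and among them is one with two inequivalent derivations.

The article is organized as follows. Section~\ref{sec:prelim} contains the definitions and some tools. In Section~\ref{sec:existence} we adapt the construction of the derivation from \cite{VW26} to weights and non-conservative forms. Section~\ref{sec:sqrt} is the technical core and treats the square roots described above. The characterization is proved in Section~\ref{sec:char}. Section~\ref{sec:unique} deals with the integral representation (Theorem~\ref{thm:integral}) and uniqueness (Theorem~\ref{thm:unique}), and Section~\ref{sec:examples} with the two counterexamples.

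\section{Preliminaries}\label{sec:prelim}

In this section we fix the notation and prove some auxiliary results. Throughout the article, $M$ is a von Neumann algebra and $\phi$ is a normal semifinite faithful weight on $M$. Inner products are linear in the second argument.

\subsection{Weights and Tomita algebras}

We refer to \cite[Chapters VI--IX]{Tak03} for the facts in this subsection. Let $\fn=\{x\in M\mid\phi(x^\ast x)<\infty\}$ and $\fp=\{x\in M_+\mid\phi(x)<\infty\}$, and let $\Lambda\colon\fn\to L^2(M)$ be the GNS map, which is closed. We write $J$, $\Delta$ and $\sigma$ for the modular conjugation, operator and group, and put $U_z=\Delta^{iz}$. The right action of $M$ on $L^2(M)$ is $\xi y=Jy^\ast J\xi$. If $\phi$ is a state, we let $\Omega=\Lambda(1)$.

The maximal Tomita algebra $\fA_\phi$ consists of all $a\in\bigcap_z\dom(U_z)$ such that $U_za\in\Lambda(\fn\cap\fn^\ast)$ for all $z\in\IC$. With $\pi_l(\Lambda(x))=x$, the map $z\mapsto\sigma_z(\pi_l(a))=\pi_l(U_za)$ is entire in norm for $a\in\fA_\phi$. The product and the involutions are
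\begin{equation*}
ab=\pi_l(a)b=\pi_r(b)a=a\,\sigma_{i/2}(\pi_l(b)),\qquad a^\sharp=\Delta^{-1/2}Ja,\qquad a^\flat=\Delta^{1/2}Ja,
\end{equation*}
and $\pi_l(a^\sharp)=\pi_l(a)^\ast$, $\pi_r(a^\flat)=\pi_r(a)^\ast$. A \emph{Tomita subalgebra} is a subalgebra $\fA\subset\fA_\phi$ that is invariant under $J$ and all $U_z$. We call it dense if it is dense in $L^2(M)$, and we write $C^\ast(\fA)$ for the norm closure of $\pi_l(\fA)$. The modular group is point-norm continuous on $C^\ast(\fA)$.

For $x\in\fn\cap\fn^\ast$ let $\iota(x)=\Delta^{1/4}\Lambda(x)$. Then $J\iota(x)=\iota(x^\ast)$, and the closure of $\iota(\fp)$ is the self-dual cone $L^2_+(M)$. For $w\in\fp$ let $\phi_w\in M_\ast^+$ be the vector functional of $J\Lambda(w^{1/2})$. It satisfies
\begin{equation}\label{eq:phi_w}
\phi_w(1)=\phi(w),\qquad\phi_w(x)=\ip{\iota(w),\iota(x)}\quad\text{for }x\in\fn\cap\fn^\ast,
\end{equation}
and $\phi=\sup\{\phi_w\mid w\in\fp,\,w\leq1\}$ on $M_+$.

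\subsection{Analytic generators}

Let $(\alpha_s)_{s\in\IR}$ be a strongly continuous group on a Banach space. The domain of $\alpha_z$ consists of the vectors $x$ whose orbit extends continuously to the closed strip between $\IR$ and $\IR+z$ and analytically to its interior, and $\alpha_zx$ is the value of the extension at $z$. The operator $\alpha_z$ is closed with inverse $\alpha_{-z}$. The \emph{Gaussian means}
\begin{equation*}
G_nx=\sqrt{\frac n\pi}\int_\IR e^{-ns^2}\alpha_sx\,ds
\end{equation*}
are entire and converge to $x$, the operator $\alpha_zG_n$ is bounded, and $G_n\alpha_z\subset\alpha_zG_n$ \cite{CZ76}. It follows that a dense invariant subspace of $\dom(\alpha_z)$ is a core for $\alpha_z$; see \cite[Lemma 2.5]{VW26}.

Let $\mu$ be the probability measure $2\,dt/\cosh2\pi t$ on $\IR$. Suppose that a vector-valued function $f$ is continuous on $\{\abs{\Im z}\leq1/4\}$, analytic in the interior and $O(e^{\kappa\abs{\Re z}})$ with $\kappa<2\pi$. The residue theorem for $f(z)/\sinh2\pi z$ gives
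\begin{equation}\label{eq:residue}
f(0)=\frac12\int_\IR\big(f(t+i/4)+f(t-i/4)\big)\,d\mu(t).
\end{equation}
In particular, if $\norm{\alpha_s}\leq e^{\pi\abs s}$ and $x$ is entire, then
\begin{equation}\label{eq:inverse}
x'=\frac12\int_\IR\alpha_{t-i/4}x\,d\mu(t)\quad\text{is entire and}\quad(1+\alpha_{i/2})x'=x.
\end{equation}
We will also use the inequality $\cosh2\pi t\leq e^{2\pi\abs s}\cosh2\pi(t-s)$. Together with dominated convergence, it shows that
\begin{equation}\label{eq:decay}
\lim_{\abs s\to\infty}e^{-2\pi\abs s}\int_\IR h(s+t)\,d\mu(t)=0\quad\text{for }h\in L^1(\IR,\mu).
\end{equation}
The next lemma is a variant of the Poisson representation of positive harmonic functions on a strip.

\begin{lemma}\label{lem:poisson}
Let $f$ be an entire function such that $f(t)\geq0$ and $h(t):=\Re f(t+i/4)\geq0$ for $t\in\IR$. Assume that $f(z)=O(e^{\kappa\abs{\Re z}})$ on $\{\abs{\Im z}\leq1/4\}$ for some $\kappa<6\pi$. Then the limits $c_\pm=\lim_{s\to\pm\infty}e^{-2\pi\abs s}f(s)$ exist and
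\begin{equation*}
f(s)=\int_\IR h(s+t)\,d\mu(t)+c_+e^{2\pi s}+c_-e^{-2\pi s},\qquad s\in\IR.
\end{equation*}
In particular, $f(s)\leq e^{2\pi\abs s}f(0)$.
\end{lemma}
\begin{proof}
For $\epsilon>0$, the function $if(z)(\sinh2\pi z)^{-1}(1-i\epsilon\sinh2\pi z)^{-2}$ decays exponentially on $\{0\leq\Im z\leq1/4\}$, and its only possible pole there is $0$. We move its integral from $\IR+i/4$ to the real line, indented above $0$, and take real parts. This gives
\begin{equation*}
\int_\IR\frac{h(t)\,d\mu(t)}{(1+\epsilon\cosh2\pi t)^2}=f(0)-4\epsilon\int_\IR\frac{f(t)\,dt}{(1+\epsilon^2\sinh^22\pi t)^2}\leq f(0).
\end{equation*}
Letting $\epsilon\to0$ and translating $f$, we obtain $\int h(s+t)\,d\mu(t)\leq f(s)$. Hence the Poisson integral
\begin{equation*}
p(z)=\int_\IR h(t)\Re\frac2{\cosh2\pi(t-z)}\,dt,\qquad\abs{\Im z}<1/4,
\end{equation*}
converges to a harmonic function with boundary values $h$ on both boundary lines. The kernel is positive, has mass $1$, and is at most $C/\cosh2\pi(t-\Re z)$ for $\abs{t-\Re z}\geq1$. Thus
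\begin{equation*}
0\leq p(s+iy)\leq\sup_{\abs{t-s}\leq1}h(t)+Cf(s)=O(e^{\kappa\abs s}).
\end{equation*}
The harmonic function $\Re f-p$ is even in $y$ and vanishes for $y=\pm1/4$, so it has an expansion $\sum_{n\geq1\text{ odd}}(a_ne^{2\pi ns}+b_ne^{-2\pi ns})\cos2\pi ny$. The growth bound rules out all terms with $n\geq3$, and \eqref{eq:decay} identifies $a_1$ and $b_1$ with $c_+$ and $c_-$.
\end{proof}

An operator $S$ in a Hilbert space is \emph{accretive} if $\Re\ip{\eta,S\eta}\geq0$ on its domain, and \emph{m-accretive} if in addition $1+S$ is surjective. The adjoint of an m-accretive operator is m-accretive. We call a strongly continuous group $(\cV_s)$ on a Hilbert space an \emph{accretive group} if $\cV_{-i/2}$ is accretive and \eqref{eq:growth} holds.

\begin{lemma}\label{lem:group}
If $(\cV_s)$ is an accretive group, then $\norm{\cV_s}\leq e^{\pi\abs s}$ and $\cV_{i/2}$ is m-accretive.
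\end{lemma}
\begin{proof}
For the bound, apply Lemma~\ref{lem:poisson} to $f(z)=\ip{\cV_{\bar z}\eta,\cV_z\eta}$ with $\eta$ entire. The operator $\cV_{i/2}=\cV_{-i/2}^{-1}$ is closed and accretive, so $1+\cV_{i/2}$ has closed range. The range is dense by \eqref{eq:inverse}.
\end{proof}

\begin{lemma}\label{lem:entire}
Let $\cE\colon L^2(M)\to[0,\infty]$ be a closed quadratic form such that $\cE(U_sa)\leq e^{2\pi\abs s}\cE(a)$ for all $a$ and $s\in\IR$. Then $(U_s)$ restricts to a strongly continuous group on $\dom(\cE)$ with the form norm. If $a\in\fA_\phi$ and $U_za\in\dom(\cE)$ for all $z\in\IC$, then $z\mapsto U_za$ is entire in the form norm.
\end{lemma}
\begin{proof}
If $a\in\dom(\cE)$ and $s\to0$, then $U_sa\to a$ in $L^2(M)$ and $\limsup\cE(U_sa)\leq\cE(a)$. This implies weak, and then strong, convergence in $\dom(\cE)$. Let $(V_s)$ be the restricted group. For $a$ as in the second claim we have $G_na\to a$ and $V_zG_na=G_nU_za\to U_za$ in the form norm. Since $V_z$ is closed, $a\in\dom(V_z)$.
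\end{proof}

\subsection{Completely Dirichlet forms}

Let $\cC$ be the closure of $\{\iota(x)\mid x\in\fn,\,0\leq x\leq1\}$. Approximating $x$ by $x^2(x+\epsilon)^{-1}$, one sees that $\fn$ can be replaced by $\fp$ here. A closed densely defined quadratic form $\cE$ on $L^2(M)$ with generator $L\geq0$ is a \emph{Dirichlet form} if $e^{-tL}\cC\subset\cC$ for all $t\geq0$. It is \emph{completely Dirichlet} if $(a_{jk})\mapsto\sum_{j,k}\cE(a_{jk})$ is a Dirichlet form for $(M\otimes M_n(\IC),\phi\otimes\tr)$ for all $n\in\IN$. The quantum Dirichlet forms of \cite{VW26} are the completely Dirichlet forms for a state $\phi$ that satisfy $\cE(\Omega)=0$.

Completely Dirichlet forms correspond to KMS-symmetric semigroups of normal completely positive contractions by \cite{GL99} and \cite[Corollary A.6]{SV19}. What we need is that for $T=e^{-tL}$ there is a normal completely positive contraction $\Phi$ on $M$ such that
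\begin{equation*}
\phi_v(\Phi(w))=\phi_w(\Phi(v))=\ip{\iota(v),T\iota(w)},\qquad v,w\in\fp.
\end{equation*}
Taking the supremum over $v\leq1$ gives $\phi\circ\Phi\leq\phi$. Hence $\Phi$ preserves $\fp$ and $\fn\cap\fn^\ast$, and $T\iota(w)=\iota(\Phi(w))$. Moreover, $\phi_w\circ\Phi=\phi_{\Phi(w)}$ on $\fp$, and therefore on $M$. By \eqref{eq:phi_w},
\begin{equation}\label{eq:implementation}
T\iota(x)=\iota(\Phi(x)),\qquad x\in\fn\cap\fn^\ast.
\end{equation}

To verify the Dirichlet property we use the closed convex set
\begin{equation*}
\cC_1=\{f\in L^2(M)\mid Jf=f,\ \ip{\iota(w),f}\leq\phi(w)\text{ for all }w\in\fp\}.
\end{equation*}
If $\phi$ is a state, then $\cC_1=\Omega-L^2_+(M)$.

\begin{lemma}\label{lem:C1}
A bounded operator on $L^2(M)$ that preserves $\cC_1$ also preserves $\cC$.
\end{lemma}
\begin{proof}
By self-duality, $-L^2_+(M)=\bigcap_n\frac1n\cC_1$, so it is enough to prove $\cC=L^2_+(M)\cap\cC_1$. The inclusion $\subset$ follows from \eqref{eq:phi_w}. Let $f\in L^2_+(M)\cap\cC_1$. This set is closed, convex and invariant under $(U_s)$, so after passing to Gaussian means we may assume $f=\Delta^{1/4}f_0$. For $c\in\fA_\phi$ and $w=\abs{\pi_l(Jc)}^2$ we have $\phi(w)=\norm c^2$ and $\Delta^{1/2}\Lambda(w)=cc^\flat$. Thus
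\begin{equation*}
\ip{c,\pi_r(c)f_0}=\ip{cc^\flat,f_0}=\ip{\iota(w),f}\in[0,\norm c^2].
\end{equation*}
Hence $f_0$ is left bounded and $f_0=\Lambda(x)$ with $0\leq x\leq1$.
\end{proof}

\subsection{Bimodules and derivations}

A \emph{Hilbert bimodule} over a $C^\ast$-algebra $A$ is a Hilbert space $\cH$ with commuting $\ast$-representations of $A$ and $A^{\mathrm{op}}$. We allow them to be degenerate, which accounts for non-conservative forms. The bimodule is \emph{self-dual} if it is equipped with an anti-unitary involution $\cJ$ such that $\cJ(x\eta)=(\cJ\eta)x^\ast$. If $A$ carries an automorphism group $\sigma$, an \emph{accretive bimodule} is a Hilbert bimodule with an accretive group $(\cV_s)$ such that
\begin{equation*}
\cV_s(x\eta)=\sigma_s(x)\cV_s\eta,\qquad\cV_s(\eta x)=(\cV_s\eta)\sigma_s(x).
\end{equation*}
These identities extend to complex parameters $z$ if $x\in\dom(\sigma_z)$ and $\eta\in\dom(\cV_z)$.

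If $A=C^\ast(\fA)$ and $a\in\fA$, we abbreviate $a\cdot\eta=\pi_l(a)\eta$ and $\eta\cdot a=\eta\,\sigma_{i/2}(\pi_l(a))$.

\begin{definition}
A \emph{real derivation} on a Tomita subalgebra $\fA$ is a linear map $\delta$ from $\fA$ to a self-dual Hilbert bimodule $\cH$ over $C^\ast(\fA)$ such that
\begin{equation*}
\delta(ab)=a\cdot\delta(b)+\delta(a)\cdot b,\qquad\delta(Ja)=\cJ\delta(a),\qquad a,b\in\fA.
\end{equation*}
It is \emph{minimal} if the vectors $\delta(b)$ and $a\cdot\delta(b)$ are total in $\cH$. It is an \emph{accretive derivation} if $\cH$ is an accretive bimodule and $\cV_s\cJ=\cJ\cV_s$, $\delta\circ U_s=\cV_s\circ\delta$ for all $s\in\IR$.
\end{definition}

By the product rule, the closed span of the vectors $\delta(b)$ and $a\cdot\delta(b)$ is invariant under both actions, under $\cJ$, and in the accretive case under $(\cV_s)$. So every derivation becomes minimal after shrinking its codomain.

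\section{The derivation of a completely Dirichlet form}\label{sec:existence}

In this section we show that every completely Dirichlet form is the square of an accretive derivation. We follow the plan of \cite{VW26}, which consists of an integral representation of bounded approximations and an ultraproduct. The first step of \cite{VW26} relies on the Christensen--Evans theorem and on the vector $\Omega$. We replace it by a Stinespring construction that works for weights.

The following lemma is essentially \cite[Proposition 3.6]{VW26}.

\begin{lemma}\label{lem:induction}
Let $d\colon\fA\to\tilde\cH$ be a real derivation such that $\delta(a)\colon t\mapsto d(U_ta)$ belongs to $\cH=L^2(\IR,\mu;\tilde\cH)$ for all $a\in\fA$. Then $\delta$ is an accretive derivation for the pointwise involution and
\begin{equation*}
(x\eta)(t)=\sigma_t(x)\eta(t),\qquad(\eta x)(t)=\eta(t)\sigma_t(x),\qquad(\cV_s\eta)(t)=\eta(s+t).
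\end{equation*}
\end{lemma}
\begin{proof}
The algebraic identities, strong continuity and the bound $\norm{\cV_s}\leq e^{\pi\abs s}$ are immediate. The entire functions $\eta\colon\IC\to\tilde\cH$ that are bounded on horizontal strips form a dense invariant subspace of entire vectors, hence a core for $\cV_{-i/2}$. This subspace is mapped onto itself by $\cV_{i/4}$, and \eqref{eq:residue} applied to $\ip{\eta(\bar z),\eta(z)}$ gives $\Re\ip{\cV_{i/4}\eta,\cV_{-i/4}\eta}=\norm{\eta(0)}^2\geq0$.
\end{proof}

\begin{lemma}\label{lem:stinespring}
Let $L$ be the generator of a completely Dirichlet form and $T=e^{-tL}$. There is a real derivation $d$ on $\fA_\phi$, bounded for the $L^2$-norm, such that
\begin{equation*}
\norm{d(a)}^2=2\Re\ip{\Delta^{-1/4}a,(1-T)\Delta^{1/4}a},\qquad a\in\fA_\phi.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\Phi$ be as in \eqref{eq:implementation}. Let $\cK$ be the Stinespring correspondence, obtained from $M\odot L^2(M)$ with the inner product $\ip{x\otimes\xi,x'\otimes\xi'}=\ip{\xi,\Phi(x^\ast x')\xi'}$. Since $\Phi$ is normal, the vectors $\pi_l(a)\otimes b$ with $a,b\in\fA_\phi$ are total. By \eqref{eq:implementation},
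\begin{align*}
\ip{\pi_l(a_1)\otimes b_1,\pi_l(a_2)\otimes b_2}&=\ip{\Delta^{-1/4}(b_1b_2^\flat),T\Delta^{1/4}(a_1^\sharp a_2)}\\
&=\ip{(\Delta^{-1/4}b_1)(\Delta^{1/4}Jb_2),T((\Delta^{-1/4}Ja_1)(\Delta^{1/4}a_2))}.
\end{align*}
As $T$ is self-adjoint, $\cJ_0(\pi_l(a)\otimes b)=\pi_l(Jb)\otimes Ja$ defines an anti-unitary involution, and it makes $\cK$ self-dual.

Put $V_r\xi=1\otimes\xi$ and $V_l=\cJ_0V_rJ$. These are a right and a left module map from $L^2(M)$ to $\cK$, and
\begin{equation*}
(V_la)\cdot b=\cJ_0(\pi_l(Jb)\otimes Ja)=\pi_l(a)\otimes b=a\cdot V_rb.
\end{equation*}
Hence $V_l-V_r$ satisfies the product rule. Applying $V_r^\ast$, we get $(V_r^\ast V_la)\cdot b=\Phi(\pi_l(a))b$ for all $b\in\fA_\phi$, so that $V_r^\ast V_la=\Lambda(\Phi(\pi_l(a)))=\Delta^{-1/4}T\Delta^{1/4}a$.

With $e=(1-\Phi(1))^{1/2}$ define
\begin{equation*}
d(a)=(V_la-V_ra,\,ea,\,ae)\in\cK\oplus L^2(M)\oplus L^2(M).
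\end{equation*}
Here the left action on the second summand and the right action on the third summand are zero, and the other actions are the usual ones. Then $d$ is a real derivation for the involution $(\zeta,\xi_1,\xi_2)\mapsto(-\cJ_0\zeta,J\xi_2,J\xi_1)$. The formula for the norm follows from $\norm{V_ra}^2+\norm{ea}^2=\norm{V_la}^2+\norm{ae}^2=\norm a^2$.
\end{proof}

\begin{proposition}\label{prop:existence}
If $\cE$ is a completely Dirichlet form, then $\cE(U_sa)\leq e^{2\pi\abs s}\cE(a)$ for all $a\in L^2(M)$ and $s\in\IR$, and
\begin{equation*}
\fA_\cE=\{a\in\fA_\phi\mid U_za\in\dom(\cE)\text{ for all }z\in\IC\}
\end{equation*}
is a Tomita subalgebra and a form core. There are an accretive derivation $\delta$ and a real derivation $d$ on $\fA_\cE$ such that
\begin{equation*}
\norm{\delta(a)}^2=\cE(a),\qquad\norm{d(a)}^2=\Re\cE(\Delta^{-1/4}a,\Delta^{1/4}a).
\end{equation*}
\end{proposition}
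\begin{proof}
The bounded forms $\cE_n(a)=n\ip{a,(1-e^{-L/n})a}$ increase to $\cE$. Lemma~\ref{lem:stinespring} provides real derivations $d_n$ with $\norm{d_n(a)}^2=\Re\cE_n(\Delta^{-1/4}a,\Delta^{1/4}a)$, and Lemma~\ref{lem:induction} turns them into accretive derivations $\delta_n\colon\fA_\phi\to\cH_n$ with groups $(\cV_s^{(n)})$. Formula \eqref{eq:residue} for $\cE_n(U_{\bar z}a,U_za)$ shows that $\norm{\delta_n(a)}^2=\cE_n(a)$. Hence $\cE_n\circ J=\cE_n$, $\cE_n\circ U_s\leq e^{2\pi\abs s}\cE_n$ and
\begin{equation*}
\cE_n(ab)^{1/2}\leq\norm{\pi_l(a)}\cE_n(b)^{1/2}+\norm{\pi_r(b)}\cE_n(a)^{1/2},\qquad a,b\in\fA_\phi.
\end{equation*}
These relations pass to $\cE$. In particular, $\fA_\cE$ is a Tomita subalgebra. The vectors $e^{-tL}\iota(x)$ with $t>0$ and $x\in\fn\cap\fn^\ast$ span a form core, and they lie in $\iota(\fn\cap\fn^\ast)$ by \eqref{eq:implementation}. Their Gaussian means therefore belong to $\fA_\phi$. By Lemma~\ref{lem:entire}, these means belong to $\fA_\cE$ and converge in the form norm. Thus $\fA_\cE$ is a form core.

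For $a\in\fA_\cE$ let $d(a)$ and $\delta(a)$ be the classes of $(d_n(a))$ and $(\delta_n(a))$ in the ultraproducts of the codomains along a free ultrafilter on $\IN$. These are real derivations with the stated norms. Let $\cH_0$ be the span of the vectors $\delta(b)$ and $a\cdot\delta(b)$, and let $\cH$ be its closure. The groups $(\cV^{(n)}_s)$ induce a covariant group on $\cH$ that commutes with $\cJ$ and satisfies $\norm{\cV_s}\leq e^{\pi\abs s}$. By Lemma~\ref{lem:entire}, the orbits of $\delta(b)$ and $a\cdot\delta(b)$ have the entire extensions $\delta(U_zb)$ and $U_za\cdot\delta(U_zb)$. So $(\cV_s)$ is strongly continuous and $\cH_0$ is a core for $\cV_{-i/2}$. The same formulas hold for each $\delta_n$. Consequently, for $\eta\in\cH_0$ the number $\Re\ip{\eta,\cV_{-i/2}\eta}$ is an ultralimit of numbers $\Re\ip{\eta_n,\cV^{(n)}_{-i/2}\eta_n}\geq0$.
\end{proof}

\section{Square roots in the domain of a derivation}\label{sec:sqrt}

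In this section we prove the estimate on which the converse rests. It involves neither a weight nor closability, so we work in the following setting.

Let $D$ be a non-singular positive self-adjoint operator in a Hilbert space $H$, and write $\sigma_s(x)=D^{is}xD^{-is}$. Let $\cB\subset B(H)$ be a unital $\ast$-algebra of norm-entire elements that is invariant under all $\sigma_z$, and let $B$ be its norm closure. We fix $b\in\cB$ with $\sigma_{i/2}(b)=b^\ast$ and put
\begin{equation*}
k_\lambda=1-\lambda+\lambda b^\ast b\quad(\lambda\in\IC),\qquad N_\lambda=\abs{k_\lambda^{1/2}D^{1/2}}\quad(0\leq\lambda<1).
\end{equation*}
The operator $k_\lambda^{1/2}D^{1/2}$ is closed and injective with dense range. By its polar decomposition and the self-adjointness of $N_\lambda$, there is a unique invertible $y_\lambda\in B(H)$ such that
\begin{equation}\label{eq:y}
N_\lambda=y_\lambda D^{1/2}=D^{1/2}y_\lambda^\ast,\qquad y_\lambda^\ast y_\lambda=k_\lambda.
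\end{equation}
Note that $y_0=1$. Let $\Sigma=\{z\in\IC\mid0\leq\Im z\leq1/2\}$.

We begin with an accretive version of Reid's inequality \cite{Rei51}, proved by the same iteration.

\begin{lemma}\label{lem:reid}
If $S$ is accretive and $C$ is a contraction such that $CS\subset SC^\ast$, then $\abs{\Re\ip{w,CSw}}\leq\Re\ip{w,Sw}$ for all $w\in\dom(S)$.
\end{lemma}
\begin{proof}
The operator $C^\ast$ preserves $\dom(S)$ and is symmetric for the positive semidefinite form $q(v,w)=\frac12(\ip{v,Sw}+\ip{Sv,w})$. The sequence $q_m=q(w,C^{\ast m}w)=\Re\ip{w,C^mSw}$ is bounded, and $q_m^2\leq q_0q_{2m}$ by the Cauchy--Schwarz inequality. Thus $\abs{q_1}\leq q_0^{1-2^{-n}}q_{2^n}^{2^{-n}}$, and we let $n\to\infty$.
\end{proof}

The resolvent estimate in the next proof is of the kind used in the theory of fractional powers of accretive operators \cite{Kat61}. It breaks down on the boundary of $\Sigma$, and we use the analyticity of $b$ to get past the boundary.

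\begin{lemma}\label{lem:analytic}
\leavevmode
\begin{enumerate}[(a)]
\item For each $\lambda_0\in[0,1)$ there are $\epsilon>0$ and a holomorphic $B(H)$-valued function $y(\lambda,z)$ on $\{\abs{\lambda-\lambda_0}<\epsilon\}\times\{-\epsilon<\Im z<1/2+\epsilon\}$ such that $y(\lambda,z+s)=\sigma_s(y(\lambda,z))$ for $s\in\IR$, and $y(\lambda,0)=y_\lambda$, $y(\lambda,i/2)=y_\lambda^\ast$ whenever $\lambda\in[0,1)$.
\item The operator $\sigma_z(y_\lambda)$ is invertible for all $z\in\Sigma$ and $\lambda\in[0,1)$.
\item We have $\sigma_{i/4}(y_\lambda)\geq0$ and $\sigma_{i/4}(y_\lambda)\geq1-\lambda+\lambda\sigma_{i/4}(b)$ for $\lambda\in[0,1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $v$ and $w$ denote vectors whose spectral support for $D$ is a compact subset of $(0,\infty)$.

(a) Let $\mathcal O$ be the open set of all $k\in B(H)$ whose real part is positive and invertible. It is stable under inversion. For $k\in\mathcal O$ and $0<\Im z<1/2$ define
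\begin{equation*}
\ip{v,Y_z(k)w}=\frac2\pi\int_0^\infty\ip{D^{1/2-i\bar z}v,(t^2k^{-1}+D)^{-1}D^{-iz}w}\,dt.
\end{equation*}
With $Q_t=t(t^2+D)^{-1/2}$ we have
\begin{equation*}
(t^2k^{-1}+D)^{-1}=(t^2+D)^{-1/2}(Q_tk^{-1}Q_t+1-Q_t^2)^{-1}(t^2+D)^{-1/2}.
\end{equation*}
If $\Re k^{-1}\geq c>0$, the middle factor has norm at most $\max\{1,1/c\}$. For $0<\theta<1/2$ the spectral theorem gives
\begin{equation*}
\int_0^\infty t^{1-4\theta}\norm{D^\theta(t^2+D)^{-1/2}w}^2\,dt=\norm w^2\int_0^\infty\frac{t^{1-4\theta}}{1+t^2}\,dt<\infty.
\end{equation*}
We apply this to $w$ with $\theta=\Im z$ and to $v$ with $\theta=1/2-\Im z$. By Cauchy--Schwarz, $Y_z(k)$ is a bounded operator, with a bound that is locally uniform in $(z,k)$. Its matrix coefficients are holomorphic, so it is holomorphic in $(z,k)$. Moreover,
\begin{equation}\label{eq:covariance}
Y_{z+s}(k)=\sigma_s(Y_z(k))=Y_z(\sigma_s(k)),\qquad s\in\IR.
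\end{equation}
For $\lambda\in[0,1)$ we have $D^{1/2}(t^2k_\lambda^{-1}+D)^{-1}D^{1/2}\subset N_\lambda^2(t^2+N_\lambda^2)^{-1}$. Since $\frac2\pi\int_0^\infty\frac{\nu^2}{t^2+\nu^2}\,dt=\nu$ for $\nu>0$, this yields
\begin{equation}\label{eq:coefficients}
\ip{v,Y_z(k_\lambda)w}=\ip{D^{-i\bar z}v,N_\lambda D^{-1/2-iz}w}=\ip{D^{-i\bar z}v,y_\lambda D^{-iz}w}.
\end{equation}

Choose $\epsilon>0$ such that $\sigma_\zeta(k_\lambda)\in\mathcal O$ for $\abs{\Im\zeta}<\epsilon$ and $\abs{\lambda-\lambda_0}<\epsilon$. Put
\begin{equation*}
y(\lambda,z)=Y_{z-\zeta}(\sigma_\zeta(k_\lambda)),
\end{equation*}
where $\zeta$ satisfies $\abs{\Im\zeta}<\epsilon$ and $0<\Im(z-\zeta)<1/2$. The right side is holomorphic in $\zeta$ on this strip and invariant under real translations of $\zeta$ by \eqref{eq:covariance}. Hence it does not depend on $\zeta$. For $\lambda\in[0,1)$, the identity theorem shows that the matrix coefficients of $y(\lambda,z)$ are given by the last expression in \eqref{eq:coefficients}. Together with \eqref{eq:y}, this gives the values at $z=0$ and $z=i/2$.

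(b) Let $y=y_\lambda$. By \eqref{eq:y}, $y^{-1}D^{1/2}=D^{1/2}(y^\ast)^{-1}$. So the entire function $\ip{D^{-i\bar z}v,y^{-1}D^{-iz}w}$, which is bounded on $\Sigma$, is at most $\norm{y^{-1}}\norm v\norm w$ in modulus on both boundary lines. By the three lines theorem, $s\mapsto\sigma_s(y^{-1})$ extends to a bounded weakly continuous function on $\Sigma$ that is analytic in the interior. It is inverse to $\sigma_z(y)$ on $\IR$, hence on $\Sigma$.

(c) Let $m=1-\lambda+\lambda b$. Then $m^\ast m\leq k_\lambda$, so $C=my_\lambda^{-1}$ is a contraction, and $CN_\lambda=mD^{1/2}\subset D^{1/2}m^\ast=N_\lambda C^\ast$. Lemma~\ref{lem:reid} for the vector $D^{-1/4}v$ gives $\abs{\ip{v,\sigma_{i/4}(m)v}}\leq\ip{v,\sigma_{i/4}(y_\lambda)v}$. Here we used that $\sigma_{i/4}(m)$ is self-adjoint.
\end{proof}

From now on let $(\cK,(\cV_s))$ be an accretive bimodule over $B$ with unital actions.

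\begin{lemma}\label{lem:twist}
If $p,q\in B_+\cap\dom(\sigma_{i/4})$ and $\eta\in\dom(\cV_{i/2})$, then
\begin{equation*}
\Re\ip{\eta,\sigma_{i/4}(p)(\cV_{i/2}\eta)\sigma_{i/4}(q)}\geq0.
\end{equation*}
\end{lemma}
\begin{proof}
If $p=u^2$ and $q=v^2$ with entire self-adjoint $u,v\in B$, the expression equals $\Re\ip{\zeta,\cV_{i/2}\zeta}$ for $\zeta=\sigma_{-i/4}(u)\eta\sigma_{-i/4}(v)$. It therefore suffices to show that $\sigma_{i/4}(p)$ always lies in the closed convex cone generated by the elements $\sigma_{i/4}(u^2)$. With $u_m=G_m(p^{1/2})$, this cone contains
\begin{equation*}
\sigma_{i/4}(G_n(u_m^2))=\sqrt{\frac n\pi}\int_\IR e^{-ns^2}\sigma_{i/4}(\sigma_s(u_m)^2)\,ds.
\end{equation*}
As $m\to\infty$, this converges to $G_n(\sigma_{i/4}(p))$, which in turn converges to $\sigma_{i/4}(p)$.
\end{proof}

\begin{proposition}\label{prop:sqrt}
Let $\partial\colon\cB\to\cK$ be a linear map such that
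\begin{equation*}
\partial(xx')=x\,\partial(x')+\partial(x)\sigma_{i/2}(x'),\qquad\partial(\sigma_z(x))=\cV_z\partial(x)
\end{equation*}
for $x,x'\in\cB$ and $z\in\IC$, and let $\Gamma$ be the norm closure of its graph in $B\oplus\cK$. For every $\lambda\in[0,1)$ there is $\eta_\lambda\in\dom(\cV_{i/2})$ such that
\begin{equation*}
(y_\lambda,\eta_\lambda)\in\Gamma\qquad\text{and}\qquad\norm{\eta_\lambda}^2\leq\lambda\norm{\partial(b)}^2.
\end{equation*}
\end{proposition}
\begin{proof}
\emph{Step 1: Taylor coefficients.} Let $\alpha_s=\sigma_s\oplus\cV_s$. The entire vectors of $\alpha$ in $B\oplus\cK$ form a Fr\'echet algebra with the seminorms $\sup_{\abs z\leq n}\norm{\alpha_zg}$ and the product
\begin{equation*}
(x,\eta)(x',\eta')=(xx',\,x\eta'+\eta\sigma_{i/2}(x')).
\end{equation*}
Let $\cG\subset\Gamma$ be the closure of the graph of $\partial$ in this algebra. It is a subalgebra and invariant under all $\alpha_z$. By Lemma~\ref{lem:group}, the integral in \eqref{eq:inverse} converges in every seminorm, so $1+\alpha_{i/2}$ maps $\cG$ onto $\cG$. Hence there are $g_n\in\cG$ such that $g_0=(1,0)$ and
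\begin{equation}\label{eq:recursion}
\begin{split}
(1+\alpha_{i/2})g_1&=(b^\ast b-1,\partial(b^\ast b)),\\
(1+\alpha_{i/2})g_n&=-\sum_{j=1}^{n-1}\alpha_{i/2}(g_j)g_{n-j},\qquad n\geq2.
\end{split}
\end{equation}

By Lemma~\ref{lem:analytic}(a) we can expand the identity $\sigma_{i/2}(y_\lambda)y_\lambda=k_\lambda$ at $\lambda=0$. So the Taylor coefficients of $y_\lambda$ satisfy the first component of \eqref{eq:recursion}. This recursion has only one solution. Indeed, if the orbit of $x\in B(H)$ extends to $\Sigma$ and $x+\sigma_{i/2}(x)=0$, then $\sigma_{s+i/4}(x)=0$ for all real $s$ by \eqref{eq:residue}, and so $x=0$. Thus the Taylor coefficients are the first components of the $g_n$ and lie in $B$.

The map $\lambda\mapsto y_\lambda$ is real analytic on $[0,1)$. Applying functionals that annihilate $B$, we find $y_\lambda\in B$ for all $\lambda\in[0,1)$, and then $\sigma_z(y_\lambda)\in B$ for all $z\in\Sigma$. By Lemma~\ref{lem:analytic}(b), $y_\lambda^{-1}$ also belongs to $B\cap\dom(\sigma_{i/2})$.

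\emph{Step 2: The candidate for the derivative.} On $\dom(\cV_{i/2})$ define
\begin{equation*}
S_\lambda\eta=(y_\lambda^\ast)^{-1}(\cV_{i/2}\eta)y_\lambda^\ast.
\end{equation*}
This operator is accretive by Lemma~\ref{lem:twist}, applied with $q=\sigma_{i/4}(y_\lambda)$ and $p=q^{-1}$. Hence $\norm{(1+S_\lambda)\eta}^2\geq\norm\eta^2+\norm{S_\lambda\eta}^2$. If $\dom(\cV_{i/2})$ is given the graph norm, then $1+S_\lambda$ is a real analytic family of bounded operators into $\cK$, each of which is bounded below. For $\lambda=0$ it is invertible by Lemma~\ref{lem:group}. By the method of continuity, it is invertible for all $\lambda\in[0,1)$. Thus $S_\lambda$ is m-accretive, and the equation
\begin{equation}\label{eq:linear}
y_\lambda^\ast\eta_\lambda+(\cV_{i/2}\eta_\lambda)y_\lambda^\ast=\lambda\,\partial(b^\ast b)
\end{equation}
has a unique solution $\eta_\lambda$, which is real analytic in $\lambda$ for the graph norm.

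We have $\eta_0=0$ and $y_\lambda^\ast=\sigma_{i/2}(y_\lambda)$, so expanding \eqref{eq:linear} at $\lambda=0$ gives the second component of \eqref{eq:recursion}. Since $1+\cV_{i/2}$ is injective, the Taylor coefficients of $(y_\lambda,\eta_\lambda)$ are the elements $g_n\in\Gamma$. Applying functionals that annihilate $\Gamma$, we conclude that $(y_\lambda,\eta_\lambda)\in\Gamma$ for all $\lambda\in[0,1)$.

\emph{Step 3: The estimate.} We drop the index $\lambda$ and put
\begin{equation*}
c_0=\sqrt{1-\lambda}\,y^{-1},\qquad c_1=\sqrt\lambda\,by^{-1},\qquad\beta=\sqrt\lambda\,\partial(b).
\end{equation*}
Then $c_0^\ast c_0+c_1^\ast c_1=1$ and $\sigma_{i/2}(c_j)=y^\ast c_j^\ast(y^\ast)^{-1}$. The second identity implies
\begin{equation}\label{eq:commutation}
S(c_j\zeta)=c_j^\ast S\zeta,\qquad S(\zeta c_j)=(S\zeta)c_j^\ast,\qquad\zeta\in\dom(S).
\end{equation}
The first implies $\sum_j\norm{c_j\zeta}^2=\sum_j\norm{\zeta c_j^\ast}^2=\norm\zeta^2$, so that $C\zeta=\sum_jc_j^\ast\zeta c_j^\ast$ defines a contraction on $\cK$. By \eqref{eq:commutation} we have $CS\subset SC^\ast$, and taking adjoints gives $CS^\ast\subset S^\ast C^\ast$.

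Since $b^\ast=\sigma_{i/2}(b)$, the product rule reads $\partial(b^\ast b)=b^\ast\partial(b)+(\cV_{i/2}\partial(b))b^\ast$. Hence \eqref{eq:linear} becomes
\begin{equation*}
(1+S)\eta=c_1^\ast\beta+(S\beta)c_1^\ast=c_1^\ast\beta+S(\beta c_1).
\end{equation*}
As $S^\ast$ is m-accretive, we can write $\eta=(1+S^\ast)w$. Then
\begin{equation*}
\norm\eta^2=\ip{w,(1+S)\eta}=\ip{c_1w+(S^\ast w)c_1^\ast,\beta}.
\end{equation*}
Finally, Lemma~\ref{lem:reid} for $S^\ast$ gives
\begin{align*}
\sum_{j=0}^1\norm{c_jw+(S^\ast w)c_j^\ast}^2&=\norm w^2+\norm{S^\ast w}^2+2\Re\ip{w,CS^\ast w}\\
&\leq\norm w^2+\norm{S^\ast w}^2+2\Re\ip{w,S^\ast w}=\norm\eta^2.
\end{align*}
Therefore $\norm\eta^2\leq\norm\eta\norm\beta$.
\end{proof}

\section{Characterization of completely Dirichlet forms}\label{sec:char}

In this section we prove the main theorem. The first step is to turn Proposition~\ref{prop:sqrt} into a statement about $L^2(M)$.

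\begin{lemma}\label{lem:competitor}
Let $\delta\colon\fA\to\cH$ be a closable accretive derivation on a dense Tomita subalgebra, and let $\cE=\norm{\bar\delta(\cdot)}^2$. If $a\in\fA$, $Ja=a$ and $\lambda\in[0,1)$, then there is $a'\in\cC_1$ such that $\cE(a')\leq\lambda\cE(a)$ and
\begin{equation*}
\norm{a'-f}^2\leq\lambda\norm{a-f}^2+(1-\lambda)\norm f^2\quad\text{for all }f\in\cC_1.
\end{equation*}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:group}, $\cE\circ U_s\leq e^{2\pi\abs s}\cE$ on $\fA$ and hence everywhere. Lemma~\ref{lem:entire} now shows that $\delta\circ U_z=\cV_z\circ\delta$ for all $z\in\IC$.

Let $H=L^2(M)\oplus\IC$ and $D=\Delta\oplus1$. We let $A=C^\ast(\fA)$ act by zero on $\IC$ and put $\cB=\pi_l(\fA)+\IC1_H$, so that $B$ is the unitization of $A$. Consider $\cK=L^2(M)\oplus\cH$ with the group $U_s\oplus\cV_s$, where $A$ acts on $L^2(M)$ as usual from the left and by zero from the right. Extending the actions unitally makes $\cK$ an accretive bimodule over $B$. For every $\epsilon>0$, the map
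\begin{equation*}
\partial(\pi_l(c)+\gamma1_H)=(\epsilon c,\delta(c)),\qquad c\in\fA,\ \gamma\in\IC,
\end{equation*}
satisfies the assumptions of Proposition~\ref{prop:sqrt}.

Let $v=\pi_l(a)$ and $b=1-v$. Then $\sigma_{i/2}(b)=b^\ast$ because $Ja=a$. The operator $y_\lambda$ acts as $1$ on the summand $\IC$, so $u=1-y_\lambda$ belongs to $A$. By Proposition~\ref{prop:sqrt}, there are $a_n\in\fA$ such that $\pi_l(a_n)\to u$ in norm and $(\epsilon a_n,\delta(a_n))\to-\eta_\lambda$. Hence $u\in\fn$, the vector $a'=\Lambda(u)$ lies in $\dom(\cE)\cap\dom(U_{i/2})$, and
\begin{equation*}
\cE(a')\leq\lambda(\cE(a)+\epsilon^2\norm a^2).
\end{equation*}
Since $a'$ does not depend on $\epsilon$, we get $\cE(a')\leq\lambda\cE(a)$.

The graph of $\Lambda$ is closed and contains $(\sigma_s(u),U_sa')$ for real $s$, so it contains $(\sigma_{i/4}(u),U_{i/4}a')$. By Lemma~\ref{lem:analytic}(c), $\sigma_{i/4}(u)$ is self-adjoint and $\sigma_{i/4}(u)\leq1$. Thus $a'=\iota(\sigma_{i/4}(u))$, and $a'\in\cC_1$ by \eqref{eq:phi_w}.

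Let $x=\lambda v-u$. Lemma~\ref{lem:analytic}(c) also says that $w=\sigma_{i/4}(x)$ is positive, and we have $\iota(w)=\lambda a-a'$. The identity $y_\lambda^\ast y_\lambda=k_\lambda$ can be rewritten as
\begin{equation*}
x+\sigma_{i/2}(x)=x+x^\ast=\lambda v^\ast v-u^\ast u.
\end{equation*}
By \eqref{eq:residue}, it follows that
\begin{equation*}
2w+\int_\IR\sigma_t(u^\ast u)\,d\mu(t)=\lambda\int_\IR\sigma_t(v^\ast v)\,d\mu(t).
\end{equation*}
We apply the normal $\sigma$-invariant weight $\phi$ and obtain $2\phi(w)+\norm{a'}^2=\lambda\norm a^2$. In particular, $w\in\fp$. For $f\in\cC_1$ we conclude that
\begin{equation*}
\lambda\norm{a-f}^2+(1-\lambda)\norm f^2-\norm{a'-f}^2=2\phi(w)-2\ip{\iota(w),f}\geq0.\qedhere
\end{equation*}
\end{proof}

\begin{theorem}\label{thm:main}
Let $\phi$ be a normal semifinite faithful weight on a von Neumann algebra $M$. For a quadratic form $\cE$ on $L^2(M)$ the following are equivalent:
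\begin{enumerate}[(i)]
\item $\cE$ is completely Dirichlet with respect to $\phi$.
\item There are a dense Tomita subalgebra $\fA$ and a closable accretive derivation $\delta$ on $\fA$ such that $\dom(\cE)=\dom(\bar\delta)$ and $\cE(a)=\norm{\bar\delta(a)}^2$ for all $a\in\dom(\cE)$.
\end{enumerate}
In this case one can take $\fA=\fA_\cE$. If $\phi$ is a state, then $\cE$ is a quantum Dirichlet form if and only if {\upshape(ii)} holds with $\Omega\in\fA$ and unital bimodule actions.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:existence} shows that (i) implies (ii) with $\fA=\fA_\cE$.

Assume (ii), let $L=\delta^\ast\bar\delta$, and fix $\tau>0$ and $f\in\cC_1$. The vector $g=(1+\tau L)^{-1}f$ and the functional $I(a)=\tau\cE(a)+\norm{a-f}^2$ satisfy
\begin{equation*}
I(a)\geq I(g)+\norm{a-g}^2,\qquad a\in L^2(M).
\end{equation*}
Since $\cE\circ J=\cE$, we have $Jg=g$, and there are $a_n\in\fA$ with $Ja_n=a_n$ and $I(a_n)\to I(g)$. Lemma~\ref{lem:competitor} with $\lambda=1-1/n$ gives $a_n'\in\cC_1$ such that $I(a_n')\leq I(a_n)+\norm f^2/n$. Hence $a_n'\to g$, and so $g\in\cC_1$.

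Thus the resolvents $(1+\tau L)^{-1}$ preserve $\cC_1$, and so does $e^{-tL}=\lim_n(1+tL/n)^{-n}$. By Lemma~\ref{lem:C1}, $\cE$ is a Dirichlet form. Applying $\delta$ entrywise gives a closable accretive derivation from $M_n(\fA)$ to $M_n(\cH)$, where $\cV_s$ acts entrywise and the involution is $(\eta_{jk})\mapsto(\cJ\eta_{kj})$. The same argument therefore applies to all amplifications of $\cE$, which proves (i).

Let $\phi$ be a state. If $\Omega\in\fA$ and the actions are unital, then $\delta(\Omega)=2\delta(\Omega)$, so $\cE(\Omega)=0$. Conversely, if $\cE(\Omega)=0$, then $\Omega\in\fA_\cE$ and $\delta(a)=\Omega\cdot\delta(a)=\delta(a)\cdot\Omega$. Hence the actions are unital if $\delta$ is chosen minimal.
\end{proof}

\begin{remark}
A strongly continuous unitary group is an accretive group. In this case $\cE$ is invariant under $(U_s)$, and Theorem~\ref{thm:main} gives the main theorem of \cite{Wir24} without the assumption that the bimodule is normal.
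\end{remark}

The second part of the next corollary extends the construction of \cite{Par00,BK02}, for the density of $\mu$, from commutators to general closable derivations.

\begin{corollary}
Let $\fA$ be a dense Tomita subalgebra.
\begin{enumerate}[(a)]
\item If $\cE$ is completely Dirichlet and $\fA\subset\dom(\cE)$, then the closure of $\cE|_\fA$ is completely Dirichlet.
\item If $d$ is a closable real derivation on $\fA$ and $t\mapsto d(U_ta)$ is square integrable for $\mu$ for all $a\in\fA$, then the form $a\mapsto\int_\IR\norm{d(U_ta)}^2\,d\mu(t)$ is closable, and its closure is completely Dirichlet.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), restrict the derivation of $\cE$ to $\fA\subset\fA_\cE$. For (b), let $\delta$ be as in Lemma~\ref{lem:induction}. If $a_n\to0$ and $\delta(a_n)\to\eta$, then along a subsequence $d(U_ta_n)\to\eta(t)$ almost everywhere. Hence $\eta=0$, and $\delta$ is closable. In both cases Theorem~\ref{thm:main} applies.
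\end{proof}

\section{Integral representation and uniqueness}\label{sec:unique}

In this section we extend the integral representation \cite[Theorem 3.3]{VW26} and the uniqueness theorem \cite[Theorem 4.7]{VW23} beyond bounded forms. Let $\cE$ be a completely Dirichlet form.

\begin{theorem}\label{thm:integral}
For $a\in\fA_\cE$ the limits $\cE_\pm(a)=\lim_{s\to\pm\infty}e^{-2\pi\abs s}\cE(U_sa)$ exist, and the real derivation $d$ from Proposition~\ref{prop:existence} satisfies
\begin{equation*}
\cE(a)=\int_\IR\norm{d(U_ta)}^2\,d\mu(t)+\cE_+(a)+\cE_-(a).
\end{equation*}
There is a function $q\colon\fA_\cE\to[0,\infty)$ with $\cE(a)=\int_\IR q(U_ta)\,d\mu(t)$ for all $a\in\fA_\cE$ if and only if $\cE_+=\cE_-=0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:entire} and Proposition~\ref{prop:existence}, the function $f(z)=\cE(U_{\bar z}a,U_za)$ is entire and $O(e^{2\pi\abs{\Re z}})$ on horizontal strips, and $\Re f(t+i/4)=\norm{d(U_ta)}^2$. So the first claim follows from Lemma~\ref{lem:poisson}. The second follows from the first and \eqref{eq:decay}.
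\end{proof}

The terms $\cE_\pm$ vanish if $\cE$ is bounded or invariant under $(U_s)$. Thus the next theorem covers both the bounded and the GNS-symmetric case.

\begin{theorem}\label{thm:unique}
Assume that $\cE_+=\cE_-=0$. Let $\delta\colon\fA\to\cH$ and $\delta'\colon\fA\to\cH'$ be minimal real derivations on a Tomita subalgebra $\fA\subset\fA_\cE$ such that $\norm{\delta(a)}^2=\norm{\delta'(a)}^2=\cE(a)$ for $a\in\fA$. Then there is a unique unitary bimodule map $\Theta\colon\cH\to\cH'$ with $\Theta\circ\delta=\delta'$. It intertwines the involutions and, if both derivations are accretive, the groups.
\end{theorem}
\begin{proof}
The bilinear form $[\eta,\zeta]=\ip{\cJ\eta,\zeta}$ is symmetric and satisfies $[\eta,\zeta x]=[x\eta,\zeta]$. Put $F(a,b,c)=[\delta(a),b\cdot\delta(c)]$ and $\rho(a,b,c)=(b,U_{i/2}c,a)$. By the product rule,
\begin{equation*}
(F+F\circ\rho)(a,b,c)=[\delta(a),\delta(bc)]=\cE(Ja,bc).
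\end{equation*}
The same holds for the form $F'$ defined by $\delta'$, so $F-F'$ changes sign under $\rho$. Since $\rho^3$ applies $U_{i/2}$ to all three arguments, the entire function
\begin{equation*}
g(z)=(F-F')(U_za,U_zb,U_zc)
\end{equation*}
satisfies $g(z+i/2)=-g(z)$. Hence $g(z)=\sum_{n\text{ odd}}\gamma_ne^{2\pi nz}$. The bound
\begin{equation*}
\abs{g(z)}\leq2\norm{\pi_l(U_zb)}\,\cE(U_za)^{1/2}\cE(U_zc)^{1/2}
\end{equation*}
shows that $g(z)=O(e^{2\pi\abs{\Re z}})$ on horizontal strips, so that $\gamma_n=0$ for $n\neq\pm1$. As $\cE_\pm=0$, it also shows that $g(s)=o(e^{2\pi\abs s})$ on $\IR$. Thus $g=0$ and $F=F'$.

All inner products between the vectors $\delta(b)$ and $a\cdot\delta(b)$ are values of $\cE$ or $F$. So $\delta(b)\mapsto\delta'(b)$, $a\cdot\delta(b)\mapsto a\cdot\delta'(b)$ extends to a unitary $\Theta$. The remaining claims can be checked on these vectors.
\end{proof}

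\section{Two counterexamples}\label{sec:examples}

In this section we show that the constant in \eqref{eq:growth} is optimal and that Theorem~\ref{thm:unique} fails without the assumption $\cE_\pm=0$. Both examples are built from the same free Araki--Woods factor.

On $H=L^2(\IR,d\theta)$ let $(u_sf)(\theta)=f(\theta-2\pi s)$, and let $p$ be multiplication by $e^\theta$, so that $pu_s=e^{2\pi s}u_sp$. The domain of $u_{-i/2}$ is the Hardy space of the strip $\{0<\Im\theta<\pi\}$. For $f$ in this space put $f^\sharp(\theta)=\overline{f(\theta+i\pi)}$, and let $K=\{f\mid f^\sharp=f\}$. Let $\cF$ be the full Fock space over $H$, with vacuum $\Omega$ and left creation operators $\ell(f)$, and let
\begin{equation*}
M=\{\ell(f)+\ell(f)^\ast\mid f\in K\}''.
\end{equation*}
By \cite{Shl97}, $\Omega$ is cyclic and separating for $M$. For the vacuum state, $U_s$ acts as $u_s$ on each tensor factor and $J(f_1\otimes\dots\otimes f_n)=\bar f_n\otimes\dots\otimes\bar f_1$.

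The span $H_0$ of the functions $e^{-\theta^2+w\theta}$, $w\in\IC$, is dense in $H$ and invariant under complex conjugation, all $u_z$ and all powers of $p$. The algebraic Fock space $\fA$ over $H_0$ is a dense Tomita subalgebra. It is generated by $\Omega$ and $H_0$, and $\pi_l(f)=\ell(f)+\ell(f^\sharp)^\ast$ for $f\in H_0$.

\begin{proposition}\label{prop:sharp}
There is a closable real derivation $\delta$ on $\fA$, with values in a normal unital bimodule, that satisfies all conditions for an accretive derivation except that $\norm{\cV_s}=e^{3\pi s}$, and for which $\norm{\bar\delta(\cdot)}^2$ is not completely Dirichlet.
\end{proposition}
\begin{proof}
Let $\cH=\cF\otimes H\otimes\cF$, with the left action on the first factor and the right action on the last. Put $\cJ(a\otimes f\otimes b)=Jb\otimes\bar f\otimes Ja$ and $\cV_s=e^{3\pi s}U_s\otimes u_s\otimes U_s$. The operator $\cV_{-i/2}$ is $i$ times a positive self-adjoint operator, so it is accretive. We define a weighted version of the free difference quotient \cite{Voi98} by $\delta(\Omega)=0$ and
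\begin{equation*}
\delta(f_1\otimes\dots\otimes f_n)=\sum_{k=1}^n(f_1\otimes\dots\otimes f_{k-1})\otimes p^{3/2}f_k\otimes(f_{k+1}\otimes\dots\otimes f_n).
\end{equation*}
Clearly $\delta\circ J=\cJ\circ\delta$ and $\delta\circ U_s=\cV_s\circ\delta$. The formula for $\pi_l(f)$ gives $\delta(fb)=f\cdot\delta(b)+\delta(f)\cdot b$ for $f\in H_0$ and $b\in\fA$, and the product rule follows by induction.

The summands in the definition of $\delta$ are orthogonal, so $\norm{\delta(a)}^2=\ip{a,d\Gamma(p^3)a}$, where $d\Gamma$ denotes the differential second quantization. This form is closable. It satisfies $\norm{\delta(U_sa)}^2=e^{6\pi s}\norm{\delta(a)}^2$, so its closure is not completely Dirichlet by Proposition~\ref{prop:existence}.
\end{proof}

For the second example, let $N$ be a von Neumann algebra with a cyclic and separating unit vector $\Omega$. Let $P$ be a positive self-adjoint operator, put $W_r=e^{irP}$, and assume that
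\begin{equation}\label{eq:borchers}
P\Omega=0,\quad JPJ=P,\quad PU_s=e^{2\pi s}U_sP,\quad W_rNW_{-r}\subset N\text{ for }r\geq0.
\end{equation}
These are the half-sided translations of Borchers \cite{Bor92}. It is known that $e^{-tP}$ preserves the positive cone in this situation; see \cite{Kos04}. In fact, with $\beta_t=W_t\cdot W_{-t}$ for $t\geq0$, the identity
\begin{equation*}
U_s\beta_t(x)\Omega=\exp(ite^{-2\pi s}P)U_sx\Omega,\qquad x\in N,
\end{equation*}
can be continued analytically to $s=-i/4$, where it reads $\iota(\beta_t(x))=e^{-tP}\iota(x)$. Since $\beta_t$ is a unital $\ast$-homomorphism, $\cE^P(a)=\norm{P^{1/2}a}^2$ is a quantum Dirichlet form. It satisfies $\cE^P_+=\cE^P$. So if $P\neq0$, it has no integral representation as in the last part of Theorem~\ref{thm:integral}.

The derivation can be written down explicitly. Let $\cH_P=L^2(\IR,\frac{dr}{2\pi r^2};L^2(N))$ and
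\begin{gather*}
(x\eta y)(r)=\begin{cases}\beta_r(x)\eta(r)y&\text{if }r>0,\\x\eta(r)\beta_{-r}(y)&\text{if }r<0,\end{cases}\\
(\cJ\eta)(r)=J\eta(-r),\qquad(\cV_s\eta)(r)=U_s\eta(e^{2\pi s}r),\qquad\delta_P(a)(r)=W_ra-a.
\end{gather*}
Since $\int_\IR\abs{e^{ir\nu}-1}^2\frac{dr}{2\pi r^2}=\nu$ for $\nu\geq0$, we have $\norm{\delta_P(a)}^2=\cE^P(a)$. The relations in \eqref{eq:borchers} show that $(\cV_s)$ is covariant and commutes with $\cJ$, and that $\delta_P$ intertwines $J$ with $\cJ$ and $U_s$ with $\cV_s$. The group $(e^{-\pi s}\cV_s)$ is unitary, so $\cV_{-i/2}$ is $-i$ times a positive self-adjoint operator. For $r>0$ the product rule follows from
\begin{equation*}
W_r(ab)=\beta_r(\pi_l(a))W_rb,\qquad(W_ra)\cdot b=\beta_r(\pi_l(a))b,
\end{equation*}
and for $r<0$ it follows by applying $\cJ$. Thus $\delta_P$ is an accretive derivation on $\fA_{\cE^P}$.

\begin{proposition}\label{prop:nonunique}
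There is a quantum Dirichlet form $\cE$ with two minimal accretive derivations $\delta$ and $\delta'$ on $\fA_\cE$, both with values in normal unital bimodules, such that $\norm{\delta(a)}^2=\norm{\delta'(a)}^2=\cE(a)$ for all $a\in\fA_\cE$, but no bimodule map $\Theta$ satisfies $\Theta\circ\delta=\delta'$.
\end{proposition}
\begin{proof}
For $r\geq0$, the function $\exp(ire^\theta)$ is bounded on $\{0\leq\Im\theta\leq\pi\}$, and its values at $\theta\in\IR$ and $\theta+i\pi$ are complex conjugates. Hence $e^{irp}K\subset K$, and $P=d\Gamma(p)$ satisfies \eqref{eq:borchers} for $M$. Consequently, $P_1=P\otimes1$, $P_2=1\otimes P$ and $P_1+P_2$ satisfy \eqref{eq:borchers} for $N=M\mathbin{\bar\otimes}M$.

Let $\cE=\cE^{P_1+P_2}=\cE^{P_1}+\cE^{P_2}$. Take $\delta=\delta_{P_1}\oplus\delta_{P_2}$ and $\delta'=\delta_{P_1+P_2}$ on $\fA_\cE$, with their minimal codomains. For $0\neq f\in H_0$, consider the elements $a=f\otimes\Omega$ and $b=\Omega\otimes f$ of $\fA_\cE\subset\cF\otimes\cF$. We have $\delta_{P_1}(b)=0$, and both $a\cdot\delta_{P_2}(b)$ and $\delta_{P_2}(b)\cdot a$ equal $r\mapsto f\otimes(e^{irp}f-f)$. Thus $a\cdot\delta(b)-\delta(b)\cdot a=0$. On the other hand, for $r>0$,
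\begin{equation*}
(a\cdot\delta'(b)-\delta'(b)\cdot a)(r)=(e^{irp}f-f)\otimes(e^{irp}f-f)\neq0.\qedhere
\end{equation*}
\end{proof}

\begin{remark}
We do not know whether there are forms with $\cE_++\cE_-\neq0$ whose derivation is nevertheless unique.
\end{remark}

\end{document}
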